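\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\hdim}{hdim}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathfrak h}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}

\newtheorem{dummy}{Dummy}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{thm}[dummy]{Theorem}
\newtheorem{prop}[dummy]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[dummy]{Remark}

\begin{document}

\title{The Hausdorff spectrum of the Nottingham group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Nottingham group is the group of formal power series $t+a_2t^2+\cdots$ over $\F_p$, under substitution.
The study of the Hausdorff dimensions of its closed subgroups was begun by Barnea and Shalev in 1997.
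We determine all those dimensions for every odd prime $p$.
One of them, $2/p-1/p^2$, belongs to an exceptional subgroup which we construct.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $p$ be a prime and let $K=\F_p((t))$, with its usual valuation $v$.
The {\em Nottingham group} $J$ consists of the continuous automorphisms $f$ of $K$ such that $f(t)\in t+t^2\F_p[[t]]$.
The {\em depth} of $f$ is $D(f)=v(f(t)-t)-1$.
The subgroups $J_n=\{f:D(f)\ge n\}$ form a central series with factors of order $p$, which makes $J$ a pro-$p$ group.

By a theorem of Camina~\cite{Cam}, every countably based pro-$p$ group embeds in $J$.
One way of singling out its large subgroups is Hausdorff dimension, which was brought to profinite groups by Abercrombie~\cite{Abe} and by Barnea and Shalev~\cite{BS}.
For a closed subgroup $H$ of $J$ it is given by
\[
\hdim H=\liminf_{n\to\infty}\frac{\log|HJ_n:J_n|}{\log|J:J_n|},
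\]
and so it equals the lower density of the set of depths $I(H)=\{D(f):1\ne f\in H\}$.
The set of all these dimensions is the {\em Hausdorff spectrum} of $J$.

Barnea and Shalev studied the spectrum through the graded Lie algebra of $J$, which is the positive part of a loop algebra of the Witt algebra (see also~\cite{BSZ}).
For $p>5$ they showed that the only dimensions exceeding $3/p$ are reciprocals of integers.
Barnea and Klopsch~\cite{BK} then introduced {\em index-subgroups,} which are defined by prescribing the exponents allowed in $f(t)$.
For odd $p$ the dimensions of those are the numbers in $[0,1/p]$ and the numbers $1/p+1/p^r$ and $1/s$.
Ershov~\cite{Ers} found subgroups modelled on $\mathfrak{sl}_2$, which account for $3/p$ and $3/(2p)$.

As far as we know, it has remained open which other numbers occur, the difficulty lying between $1/p$ and $2/p$.
The graded Lie algebra is of no help there, because every number in that interval is the density of one of its metabelian graded subalgebras.
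Our main result settles the question for odd $p$.

\begin{thm}\label{thm:spectrum}
For an odd prime $p$ the Hausdorff spectrum of $J$ equals
\[
\Bigl[0,\frac1p\Bigr]
\cup\Bigl\{\frac1p+\frac1{p^r}:r\ge1\Bigr\}
\cup\Bigl\{\frac2p-\frac1{p^2},\ \frac3{2p},\ \frac3p\Bigr\}
\cup\Bigl\{\frac1s:1\le s<p\Bigr\}.
\]
\end{thm}

That no other values occur is a consequence of a more precise statement.
Call two subsets of $\N=\{1,2,\ldots\}$ {\em almost equal} if their symmetric difference is finite.
Call a subset {\em eventually periodic} if it is almost equal to a union of residue classes for some modulus.

\begin{thm}\label{thm:depths}
Let $p$ be odd, and let $H$ be a closed subgroup of $J$ with $\hdim H>1/p$.
Then $I(H)$ is eventually periodic, and one of the following holds:
\begin{itemize}
\item $\hdim H$ equals $3/p$, or $3/(2p)$, or $1/s$ for some integer $s<p$;
\item $I(H)$ is almost equal to $(p\N-k)\cup p^r\N$, where $0<k<p$ and $r\ge1$;
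\item $I(H)$ is almost equal to $(p\N-k)\cup\{pn:p\nmid n+k\}$, where $0<k<p$.
\end{itemize}
\end{thm}

In particular, above $1/p$ the lower limit which defines $\hdim H$ is a proper limit.
The last possibility in Theorem~\ref{thm:depths} is not realized by any of the subgroups recalled above.
Our final result shows that it does occur.

\begin{thm}\label{thm:exceptional}
For every odd prime $p$ there is a closed subgroup $H$ of $J$ with
$I(H)=(p\N-1)\cup\{pn:p\nmid n+1\}$, and hence with $\hdim H=2/p-1/p^2$.
\end{thm}

The strategy for the crucial part of the proof has a parallel in work of Iusa, Mattarei and Scarbolo~\cite{IMS} on graded Lie algebras of maximal class, which builds on~\cite{Mat}.
They convert the adjoint action of one well-chosen element into the vanishing of a range of coefficients of a polynomial.
They decide which ranges are possible by sorting exponents into residue classes modulo $p$, and they realize the exceptional solutions by first-order differential operators.

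In our setting, sorting exponents modulo $p$ turns each element of $K$ into a polynomial of degree less than $p$ over $K^p$.
Depths missing from $I(H)$ make a range of top coefficients of certain such polynomials vanish.
The adjoint action of a single first-order differential operator then shows that the range has length at most one (Proposition~\ref{prop:polynomials}).
Length one is the case of Theorem~\ref{thm:exceptional}.
The proofs depend on none of the results quoted so far.
We do not treat $p=2$, or the Nottingham groups over larger finite fields.

The paper is arranged as follows.
Section~\ref{sec:operators} collects estimates on depths, and Section~\ref{sec:ring} attaches to $H$ a Lie ring of derivations of $K$.
When that spans a simple Lie algebra over $K^p$ we find $\hdim H$ in Section~\ref{sec:simple}.
Otherwise $H$ preserves an affine structure, as we show in Section~\ref{sec:affine}.
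Section~\ref{sec:polynomials} isolates the polynomial argument, which we apply in Section~\ref{sec:proof} to prove Theorem~\ref{thm:depths}.
In Section~\ref{sec:construction} we prove Theorem~\ref{thm:exceptional} and realize the remaining values of Theorem~\ref{thm:spectrum}.

\section{Depths and differential operators}\label{sec:operators}

From now on $p$ is odd, and congruences are modulo $p$ unless stated otherwise.
For an additive map $X\colon K\to K$ we set $v(X)=\inf_{x\ne0}\bigl(v(Xx)-v(x)\bigr)$, and we write $O(m)$ for any such map with $v(X)\ge m$.
Elements of $K$ are identified with multiplication operators, and products of operators are compositions.

Let $W=K\,d/dt$ be the space of derivations of $K$, and let $\cD=W\oplus K$ be the space of differential operators of order at most one.
Both are Lie algebras over $K^p$, and $v(x\,d/dt+\mu)=\min\{v(x)-1,v(\mu)\}$.
For nonzero $x\in K$ and $\xi,\eta\in W$, and for $1\ne f\in J$, inspection of leading terms gives
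\begin{align}
v(f(x)-x)&\ge v(x)+D(f),&&\text{with equality iff }v(x)\not\equiv0,\label{eq:action}\\
v([\xi,\eta])&\ge v(\xi)+v(\eta),&&\text{with equality iff }v(\xi)\not\equiv v(\eta).\label{eq:bracket}
\end{align}
When $x\in K^p$, taking $p$th powers improves the first bound to $v(x)+pD(f)$.

We write $v(M)$ for the set of valuations of the nonzero elements of $M$.
Because the residue field is $\F_p$, successive approximation yields two facts.
Closed additive subgroups $M\subseteq M'$ of $W$ with $v(M)=v(M')$ coincide.
Also, if $E$ is an infinite closed subfield of $K$, then the dimension of an $E$-subspace $M$ of $W$ equals the number of cosets of $v(E)$ which make up $v(M)$.

We will need a group slightly larger than $J$.
Let $G$ be the group of operators $\gamma=\alpha f$, where $\alpha\in1+t\F_p[[t]]$ and $f\in J$.
Set
\[
\xi_f=(f(t)-t)\frac d{dt},\qquad
X_\gamma=\xi_f+(\alpha-1)\in\cD,\qquad
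D(\gamma)=v(X_\gamma).
\]
Thus $D(\gamma)=\min\{D(f),v(\alpha-1)\}$.
Taylor's formula, with Hasse derivatives, shows that
\begin{equation}\label{eq:Taylor}
\gamma-1=X_\gamma+O(2D(\gamma)).
\end{equation}
Our group commutators are $[\gamma,\gamma']=\gamma^{-1}\gamma'^{-1}\gamma\gamma'$, while brackets of elements of $\cD$ are Lie brackets.

\begin{lemma}\label{lemma:estimates}
Let $\gamma,\gamma'\in G$ and $X,Y\in\cD$ satisfy
\[
\gamma-1=X+O(a+m),\qquad \gamma'-1=Y+O(b+m),
\]
where $v(X)\ge a$, $v(Y)\ge b$ and $1\le m\le\min\{a,b\}$.
Then $[\gamma,\gamma']-1=[X,Y]+O(a+b+m)$.
If $a=b$, then $\gamma\gamma'-1=X+Y+O(a+m)$.
\end{lemma}

\begin{proof}
We have $[\gamma,\gamma']-1=\gamma^{-1}\gamma'^{-1}\bigl((\gamma-1)(\gamma'-1)-(\gamma'-1)(\gamma-1)\bigr)$, where $\gamma^{-1}\gamma'^{-1}=1+O(m)$.
For the second assertion, expand $\gamma\gamma'$ in terms of $\gamma-1$ and $\gamma'-1$.
\end{proof}

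In particular, for nontrivial $f,g\in J$ we recover the familiar rule
\begin{equation}\label{eq:commutator}
D([f,g])\ge D(f)+D(g),\qquad\text{with equality iff }D(f)\not\equiv D(g).
\end{equation}
In the same way, for $\eta\in W$ we have
\begin{equation}\label{eq:conjugate}
f\eta f^{-1}-\eta=[\xi_f,\eta]+O(v(\eta)+2D(f)).
\end{equation}
This has valuation exactly $v(\eta)+D(f)$ when $D(f)\not\equiv v(\eta)$.

\section{The Lie ring of a subgroup}\label{sec:ring}

The graded Lie algebra of a subgroup records only the leading terms of its elements.
To retain all terms we rescale deep elements by powers of $t^p$, which commute with $\cD$, and pass to a limit.

Fix an idempotent ultrafilter on $\N$.
These exist by Ellis' lemma, and their use to produce sumsets goes back to Galvin and Glazer, see~\cite[Chapters~2 and~5]{HS}.
We say that {\em most} $n$ have some property if the set of those which do belongs to the ultrafilter.
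What we need from idempotency is that if two sets $T$ and $T'$ belong to the ultrafilter, then so does $T+T'$.
It follows that, for any given $N$, most $n$ are multiples of $N$, and hence most $n$ are as large as we please.

For a subgroup $\Gamma$ of $G$, let $\cL(\Gamma)$ consist of those $X\in\cD$ with the following property:
for each $m$, and then for most $n$, there is $\gamma\in\Gamma$ such that
\begin{equation}\label{eq:approx}
\gamma-1=t^nX+O(n+m).
\end{equation}
Here $D(\gamma)\ge n+\min\{v(X),m\}$, and so $2D(\gamma)\ge n+m$ when $n$ is large.
By Equation~\eqref{eq:Taylor} we may therefore replace $\gamma-1$ with $X_\gamma$ in the definition.

Elements of $\cL(\Gamma)$ are supplied by compactness.
Suppose that for most $n$ we are given $\gamma_n\in\Gamma$, with $D(\gamma_n)-n$ bounded below.
Then $t^{-n}X_{\gamma_n}$ converges along the ultrafilter, and the limit belongs to $\cL(\Gamma)$.

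\begin{lemma}\label{lemma:ring}
The set $\cL(\Gamma)$ is a closed Lie subring of $\cD$, invariant under conjugation by $\Gamma$.
\end{lemma}

\begin{proof}
It is closed by its definition, and it is an additive subgroup by Lemma~\ref{lemma:estimates}.
Let $X,Y\in\cL(\Gamma)$, and let $m$ be given.
Let $T$ and $T'$ be the sets of large multiples of $p$ for which Equation~\eqref{eq:approx} can be solved for $X$ and for $Y$, with a sufficiently large number in place of $m$.
Since $[t^nX,t^{n'}Y]=t^{n+n'}[X,Y]$ for $n\in T$ and $n'\in T'$, Lemma~\ref{lemma:estimates} solves Equation~\eqref{eq:approx} for $[X,Y]$ at every element of $T+T'$.
Hence $[X,Y]\in\cL(\Gamma)$.

Finally, conjugation by $\gamma=\alpha f$ preserves $\cD$ and valuations, and takes $t^nX$ to $(f(t)/t)^n\,t^n\,\gamma X\gamma^{-1}$.
The factor $(f(t)/t)^n$ is as close to $1$ as we wish for most $n$, because most $n$ are multiples of any given power of $p$.
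\end{proof}

From here to the end of Section~\ref{sec:proof}, $H$ is a closed subgroup of $J$ with $\hdim H>1/p$, and we set
\[
I=I(H),\qquad \cL=\cL(H)\subseteq W,\qquad \h=K^p\cL.
\]
Thus $\h$ is a Lie subalgebra of $W$ over $K^p$, normalized by $H$.
By the above discussion,
\begin{equation}\label{eq:valuations}
v(\cL)=\{j\in\Z:n+j\in I\text{ for most }n\}.
\end{equation}
Our hypothesis forces $I$ to meet at least two residue classes modulo $p$.
Fix two incongruent elements of $I$.
By Equation~\eqref{eq:commutator}, to any element of $I$ we can add one of those two and remain in $I$.
Hence $I$ has bounded gaps, and Equation~\eqref{eq:valuations} shows that $\h\ne0$.

\section{Subgroups with a simple Lie algebra}\label{sec:simple}

We begin by listing the possibilities for $\h$.

\begin{lemma}\label{lemma:subalgebras}
One of the following holds.
\begin{itemize}
\item[(a)] Some one-dimensional $K^p$-subspace of $W$ is normalized by $H$.
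\item[(b)] The algebra $\h$ is absolutely simple of dimension $3$ or $p$, and for each nontrivial $f\in H$ there is $h\in\h$ such that $f-1=h+O(2D(f))$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $R\subseteq\F_p$ be the set of residues of $v(\h)$, so that $|R|=\dim\h$.
By Equation~\eqref{eq:bracket}, the sum of two distinct elements of $R$ belongs to $R$.
Suppose that $R$ contains nonzero $i$ and $j$ with $j\ne\pm i$.
Adding $i$ repeatedly to $j$ we pass through $-i$ and $0$, and then adding $-i$ repeatedly to $j$ we obtain all remaining residues.
Therefore $R$ is a singleton, or $\{0,i\}$, or $\{0,\pm i\}$, or $\F_p$.
In the first two cases (a) holds, for the subspace $\h$ or $[\h,\h]$, respectively.

If $R=\{0,\pm i\}$ then $\h$ is perfect by Equation~\eqref{eq:bracket}, and a perfect Lie algebra of dimension three is absolutely simple.
If $R=\F_p$ then $\h=W$ is a form of the $p$-dimensional Witt algebra, which is simple as $p$ is odd.

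In either case write $\xi_f=h+\varepsilon$, where $h\in\h$, and either $\varepsilon=0$ or the residue of $v(\varepsilon)$ lies outside $R$.
Choose $h_0\in\h$ with $v(h_0)=0$.
By Equation~\eqref{eq:conjugate}, the element $fh_0f^{-1}-h_0-[h,h_0]$ of $\h$ equals $[\varepsilon,h_0]+O(2D(f))$.
Because $v([\varepsilon,h_0])=v(\varepsilon)\notin v(\h)$, we must have $v(\varepsilon)\ge2D(f)$.
\end{proof}

To deal with case (b) we quote two facts on polynomial identities from~\cite[Chapter~1]{Row}.
The first is due to Formanek and Razmyslov:
the algebra of $\ell\times\ell$ matrices over a field has a multilinear polynomial, with integer coefficients, whose values are scalar and not all zero.
The second is due to Rowen:
a prime ring which satisfies a polynomial identity, and whose centre is a field, is simple.
The descent to a subfield in the following proof is reminiscent of Pink's description of compact linear groups~\cite{Pin}.

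\begin{prop}\label{prop:simple}
In case {\rm(b)} of Lemma~\ref{lemma:subalgebras}, the set $I$ is eventually periodic, and $\hdim H=\dim\h/(pe)$ for some positive integer $e$.
\end{prop}

\begin{proof}
By Burnside's theorem, the nonempty products of operators $\ad\xi$, with $\xi\in\cL$, span $\End(\h)$ over $K^p$.
Hence a multilinear central polynomial for $\End(\h)$ takes a nonzero value on some such products.
Expanding that value we find a multilinear associative polynomial $Q$ over $\F_p$, and nonzero $\xi_1,\ldots,\xi_q\in\cL$, such that
\[
Q(\ad\xi_1,\ldots,\ad\xi_q)=c\quad\text{on $\h$},\qquad\text{where }0\ne c\in K^p.
\]
Note that $v(c)\ge\sum_iv(\xi_i)$.
Fix an integer $m>v(c)-\sum_iv(\xi_i)$.
Choose $g_i\in H$, and multiples $n_i$ of $p$, such that
\[
g_i-1=t^{n_i}\xi_i+O(a_i+m),\qquad\text{where }a_i=n_i+v(\xi_i)\ge m,
\]
and set $N=\sum_in_i$.

Let $1\ne f\in H$ have depth at least $m$, and let $h\in\h$ be as in Lemma~\ref{lemma:subalgebras}.
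For each monomial $x_{i_1}\cdots x_{i_q}$ of $Q$ form the commutator $[g_{i_1},[\ldots,[g_{i_q},f]\ldots]]$, and raise it to a power given by the coefficient of that monomial.
According to Lemma~\ref{lemma:estimates}, the product $f'\in H$ of these elements satisfies
\[
f'-1=t^Nc\,h+O\Bigl(\sum_ia_i+D(f)+m\Bigr).
\]
By our choice of $m$ we have $D(f')=D(f)+N+v(c)$, and $N+v(c)>0$.
Thus adding a fixed positive integer takes all large elements of $I$ into $I$, and so $I$ is eventually periodic.
By Equation~\eqref{eq:valuations}, $v(\cL)$ is then a periodic subset of $\Z$, of density $\hdim H$.

Now consider the closed subring $E=\{x\in K^p:x\cL\subseteq\cL\}$.
If $0\ne x\in E$ then $v(x)+v(\cL)\subseteq v(\cL)$, and equality holds by periodicity.
Hence $x\cL=\cL$, and so $E$ is a field.
Let $\mathcal R$ be the subring of $\End(\h)$ generated by $E$ and $\ad\cL$.
Because it spans $\End(\h)$ over $K^p$, it is prime and its centre is $\mathcal R\cap K^p$.
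That centre equals $E$, as $\mathcal R\cL\subseteq\cL$.
By Rowen's theorem $\mathcal R$ is central simple over $E$, and so the natural map $\mathcal R\otimes_EK^p\to\End(\h)$ is injective.
Restricting it to $\ad\cL\otimes_EK^p$ we find $\dim_E\cL=\dim\h$.

Since $\cL$ is infinite, so is $E$, whence $v(E)=pe\Z$ for some $e\ge1$.
Therefore $v(\cL)$ consists of exactly $\dim\h$ residue classes modulo $pe$.
\end{proof}

Because $\hdim H>1/p$, this places $H$ in the first case of Theorem~\ref{thm:depths}.

\section{Affine subgroups}\label{sec:affine}

In this section and in Section~\ref{sec:proof} we assume case (a) of Lemma~\ref{lemma:subalgebras}.

\begin{lemma}\label{lemma:affine}
There is $u\in K$, with $k=v(u)$ prime to $p$, such that every $f\in H$ satisfies $f(u)=a_fu+b_f$ for some $a_f,b_f\in K^p$.
\end{lemma}

\begin{proof}
Let $H$ normalize $K^p\eta$, where $0\ne\eta\in W$.
The derivation $\eta^p$ equals $\lambda\eta$ for some $\lambda\in K$, and $\lambda\in K^p$ because $\eta^p$ commutes with $\eta$.
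Choose $1\ne f\in H$ with $D(f)\not\equiv v(\eta)$, and write $f\eta f^{-1}=c\eta$ with $c\in K^p$.
Then $v(c-1)=D(f)$ by Equation~\eqref{eq:conjugate}, while taking $p$th powers gives $c^{p-1}\lambda=f(\lambda)$.
If $\lambda\ne0$, then $f(\lambda)/\lambda-1$ has valuation at least $pD(f)$, which is a contradiction.

Hence $\eta$ is a nilpotent $K^p$-linear map of $K$, with kernel $K^p$, and so $\eta(u)=1$ for some $u$.
Subtracting an element of $K^p$ from $u$ we achieve $v(u)\not\equiv0$.
For any $f\in H$, the derivation $f\eta f^{-1}$ is a $K^p$-multiple of $\eta$ and takes $f(u)$ to $1$.
Hence $a_f=\eta(f(u))$ belongs to $K^p$, and so does $f(u)-a_fu$.
\end{proof}

The two terms of $f(u)-u=(a_f-1)u+b_f$ have incongruent valuations, and so Equation~\eqref{eq:action} gives
\begin{equation}\label{eq:affine_depth}
D(f)=\min\{v(a_f-1),\ v(b_f)-k\}.
\end{equation}
Thus $I=A\cup B$, where the elements of $A$ are multiples of $p$ and those of $B$ are congruent to $-k$.
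Both sets are nonempty, and $A+B\subseteq B$ by Equation~\eqref{eq:commutator}.

\begin{lemma}\label{lemma:B}
The set $B$ contains all large integers congruent to $-k$.
\end{lemma}

\begin{proof}
Let $e=\gcd A$, a multiple of $p$.
Every large multiple of $e$ is a sum of elements of $A$.
Hence $B$ is almost equal to a union of residue classes modulo $e$, say $m$ of them, where $m\le e/p$.
Now $1/p<\hdim H\le(m+1)/e$ forces $m=e/p$.
\end{proof}

It remains to find $A$, and for that we normalize $u$.
Replacing $u$ with $cu$, where $0\ne c\in K^p$, multiplies $a_f$ by $f(c)/c$.
If all $a_f$ belong to $K^{p^r}$, then $A\subseteq p^r\N$ by Equation~\eqref{eq:affine_depth}.
Since $A$ is nonempty, we may choose $u$ and $r\ge1$ so that
\begin{equation}\label{eq:normalization}
a_f=\alpha_f^{p^r}\quad\text{for all }f\in H,\qquad\text{with $r$ as large as possible.}
\end{equation}
Here $\alpha_f\in1+t\F_p[[t]]$, and $\alpha_{fg}=\alpha_ff(\alpha_g)$.
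Set
\[
\delta(f)=v(\alpha_f-1),\qquad S=\{n:p^rn\in A\}.
\]
Then $D(f)\le p^r\delta(f)$, with equality for $f\ne1$ precisely when $D(f)\in A$.
From $fg=gf[f,g]$ we obtain
\[
gf(\alpha_{[f,g]})=\frac{f(\alpha_g)}{\alpha_g}\cdot\frac{\alpha_f}{g(\alpha_f)},
\]
whence
\begin{equation}\label{eq:delta}
\delta([f,g])\ge\min\{D(f)+\delta(g),\ D(g)+\delta(f)\}.
\end{equation}
By Equation~\eqref{eq:action}, equality holds if the first entry is strictly smaller than the second and $\delta(g)\not\equiv0$.

\begin{lemma}\label{lemma:correction}
There is a constant $\kappa>0$ with the following properties.
\begin{itemize}
\item[(a)] For each $m\in B$ there is $f_m\in H$ with $D(f_m)=m$ and $\delta(f_m)\ge m-\kappa$.
\item[(b)] If $f\in H$ satisfies $D(f)>\delta(f)+\kappa$, then $\delta(f)\in S$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $g\in H$ of depth $a\in A$.
In each residue class modulo $a$ which meets $B$ take the least element $m$ of $B$, and let $f_m\in H$ have depth $m$.
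Let $\kappa$ exceed $a$ and these finitely many values of $m$.
Define recursively $f_{m+a}=[f_m,g]$.
Then (a) follows by induction from Equations~\eqref{eq:commutator} and~\eqref{eq:delta}.

Now let $f$ be as in (b).
If $D(f)\in A$, then $D(f)=p^r\delta(f)$ and we are done.
If $m=D(f)\in B$, then multiplying $f$ by a suitable power of $f_m$ increases its depth.
It leaves $\delta(f)$ unchanged, because $\delta(f_m)\ge m-\kappa>\delta(f)$.
As the depth cannot exceed $p^r\delta(f)$, after finitely many such steps it belongs to $A$.
\end{proof}

\begin{lemma}\label{lemma:S}
Let $j$ be largest with $0\le j<p$ such that $S$ has infinitely many elements congruent to $jk$, and suppose that $j$ exists and is positive.
Then $S$ contains all large integers congruent to any of $0,k,\ldots,(j-1)k$.
Furthermore, if $n\equiv jk$, then the residue class of $n$ modulo $p^r$ has either finitely many or all but finitely many of its positive elements in $S$.
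\end{lemma}

\begin{proof}
Let $n\in S$ be prime to $p$ and larger than $\kappa$, and let $g\in H$ have $\delta(g)=n$ and $D(g)=p^rn$.
For $m\in B$ we have $D(g)+\delta(f_m)\ge p^rn+m-\kappa>m+n$, whence $\delta([f_m,g])=m+n$.
Also, $D([f_m,g])\ge m+p^rn>m+n+\kappa$.
Thus $m+n\in S$ by Lemma~\ref{lemma:correction}.
According to Lemma~\ref{lemma:B}, $S$ then contains all large integers congruent to $n-k$, and the first assertion follows by iteration.

Next, let $n'\in S$ with $n'<n$, and let $g'\in H$ have $\delta(g')=n'$ and $D(g')=p^rn'$.
Then $p^rn'+n<p^rn+n'$, whence $\delta([g',g])=p^rn'+n$.
The depth of $[g',g]$ is at least $p^r(n'+n)$, and so $n+p^rn'\in S$ by Lemma~\ref{lemma:correction}.

Now $S$ contains all large multiples of $p$ and some integer prime to $p$, and so it has a finite subset $S_0$ with greatest common divisor $1$.
Every large multiple of $p^r$ is a sum of elements of $p^rS_0$.
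Hence, if $n$ exceeds $\kappa$ and all elements of $S_0$, then $S$ contains all large integers congruent to $n$ modulo $p^r$.
\end{proof}

Lemma~\ref{lemma:S} uses only leading terms, and allows any value of $j$.
The purpose of the next section is to show that $j\ge p-2$.

\section{Polynomial arguments}\label{sec:polynomials}

Let $u\in K$ have valuation $k$ prime to $p$, and let $\partial=d/du$, so that $v(\partial)=-k$.
We write $x'$ for $\partial(x)$.
Each $\psi\in K$ is uniquely a polynomial in $u$ over $K^p$ of degree less than $p$, and $[u^j]\psi$ denotes the coefficient of $u^j$ in it.
A nonzero term of degree $j$ has valuation congruent to $jk$.
In particular, $v(\psi)$ is the least of the valuations of the terms of $\psi$.

We recall the Cartier operator $\cC$ on differential forms from~\cite[Section~9.2]{GS}.
It is given by
\[
\cC(\psi\,du)=([u^{p-1}]\psi)^{1/p}\,du,
\]
and does not depend on the choice of $u$, so that it commutes with $J$.
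It is additive and satisfies $\cC(x^p\omega)=x\,\cC(\omega)$.
Moreover, $\cC(\omega)=\omega$ if and only if $\omega=dh/h$ for some nonzero $h\in K$.
In particular,
\begin{equation}\label{eq:Jacobson}
[u^{p-1}]\phi=\phi^p\qquad\text{whenever }\phi=h'/h.
\end{equation}

Now let $\cM$ be a Lie subring of $K^p\partial\oplus K$ whose projection on $K^p\partial$ is surjective, and set $U=\cM\cap K$.

\begin{lemma}\label{lemma:leading}
If $\psi\in U$, then the term of highest degree of $\psi$ belongs to $U$.
\end{lemma}

\begin{proof}
Because $[b\partial+\mu,\psi]=b\psi'$, the group $U$ contains all $K^p$-multiples of $\psi'$, of $\psi''$, and so on.
Hence it contains all polynomials of degree less than that of $\psi$.
\end{proof}

Suppose that $\gamma=\alpha f\in G$, where $f(u)-au\in K^p$ for some $a\in K^p$.
Then $f\partial f^{-1}=a^{-1}\partial$, and so
\begin{equation}\label{eq:gauge}
\gamma(b\partial+\mu)\gamma^{-1}=f(b)a^{-1}(\partial-\phi)+f(\mu),\qquad\text{where }\phi=\alpha'/\alpha.
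\end{equation}

\begin{prop}\label{prop:polynomials}
Suppose that every $\psi\in U$ satisfies
\begin{equation}\label{eq:range}
[u^j]\psi=0\qquad\text{for }p-2\le j<p.
\end{equation}
Then there is a differential form $\omega$ such that $d\alpha/\alpha=f(\omega)-\omega$ for every $\gamma=\alpha f$ as above which normalizes $\cM$.
\end{prop}

\begin{proof}
Choose an element $Z=\partial+\mu_1$ of $\cM$, and write $[u^{p-1}]\mu_1=\chi^p$ with $\chi\in K$.
For any $b\partial+\mu\in\cM$ we have
\[
[Z,b\partial+\mu]=\mu'-b\mu_1'\in U.
\]
The vanishing of the coefficient of $u^{p-2}$ in this polynomial reads
\begin{equation}\label{eq:linear}
[u^{p-1}]\mu=b\chi^p.
\end{equation}
We apply this to the element $\gamma Z\gamma^{-1}=a^{-1}\partial-a^{-1}\phi+f(\mu_1)$ of $\cM$.
We have $[u^{p-1}]f(\mu_1)=a^{p-1}f(\chi)^p$, and so Equations~\eqref{eq:Jacobson} and~\eqref{eq:linear} yield
\[
-a^{-1}\phi^p+a^{p-1}f(\chi)^p=a^{-1}\chi^p.
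\]
After multiplying by $a$ and extracting $p$th roots we get $\phi=af(\chi)-\chi$.
Because $f(du)=a\,du$, the form $\omega=\chi\,du$ is as required.
\end{proof}

\section{Proof of Theorem~\ref{thm:depths}}\label{sec:proof}

By Proposition~\ref{prop:simple} we may assume that $H$ is as in Section~\ref{sec:affine}, and we keep the notation introduced there.
The operators $\alpha_ff$, for $f\in H$, form a subgroup $\Gamma$ of $G$.
We set $\cM=\cL(\Gamma)$ and $U=\cM\cap K$.
In Subsection~\ref{subsec:main} we show that $S$ contains all large integers outside one residue class modulo $p$.
In Subsection~\ref{subsec:spurious} we show that this class can be missed only when $r=1$.

\subsection{The main argument}\label{subsec:main}

We first check that Section~\ref{sec:polynomials} applies to $\cM$.
For $\gamma=\alpha_ff$ we have $v(a_f-1)=p^r\delta(f)\ge2D(\gamma)$.
Applying Equation~\eqref{eq:Taylor} for $f$ to the element $u$, we find
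\[
\xi_f=\xi_f(u)\,\partial=b_f\partial+O(2D(\gamma)).
\]
It follows that $\cM\subseteq K^p\partial\oplus K$.

Let $j\equiv-k$.
Then $n+j\in B$ for most $n$, by Lemma~\ref{lemma:B}.
The elements $f_{n+j}$ of Lemma~\ref{lemma:correction} give in the limit an element $b\partial+\mu$ of $\cM$ with $v(b\partial)=j$ and $v(\mu)\ge j-\kappa$.
Taking convergent $\F_p$-linear combinations of these, we find that
\begin{equation}\label{eq:full}
\text{for each $b\in K^p$ there is $b\partial+\mu\in\cM$ with $v(\mu)\ge v(b\partial)-\kappa$.}
\end{equation}

Next we relate $U$ to $S$.
Let $\psi\in U$ have valuation $j$, and take $m>j+\kappa$.
For most $n$ there is $\gamma=\alpha_ff\in\Gamma$ with $X_\gamma=t^n\psi+O(n+m)$.
This means that $\delta(f)=n+j$ and $D(f)\ge n+m$.
Hence Lemma~\ref{lemma:correction} shows that
\begin{equation}\label{eq:U_to_S}
\text{if $j\in v(U)$, then $n+j\in S$ for most $n$.}
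\end{equation}

Suppose now that Equation~\eqref{eq:range} holds for all $\psi\in U$.
Because $\Gamma$ normalizes $\cM$, Proposition~\ref{prop:polynomials} provides a form $\omega$ with
\[
d\alpha_f/\alpha_f=f(\omega)-\omega\qquad\text{for all }f\in H.
\]
The left-hand side is fixed by $\cC$, and so $\cC(\omega)-\omega$ is fixed by $H$.
If this form were nonzero, then $H$ would centralize the derivation $\eta$ dual to it.
By Equation~\eqref{eq:conjugate} all elements of $I$ would then be congruent to $v(\eta)$, which is not the case.
Hence $\omega=dh/h$ for some $h$, and so $\alpha_fh/f(h)\in K^p$ for all $f\in H$.
Replacing $u$ with $h^{-p^r}u$ changes $a_f$ into $(\alpha_fh/f(h))^{p^r}$, which belongs to $K^{p^{r+1}}$.
This contradicts the maximality of $r$ in Equation~\eqref{eq:normalization}.

Therefore, $U$ contains a polynomial of degree $p-2$ or $p-1$.
By Lemma~\ref{lemma:leading} it contains an element whose valuation is congruent to $(p-2)k$ or $(p-1)k$.
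By Equation~\eqref{eq:U_to_S}, the set $S$ has infinitely many elements in one of those two residue classes.
Because $p-2>0$, Lemma~\ref{lemma:S} applies, with $j=p-2$ or $j=p-1$.

If $r=1$ that lemma says that $S$ is almost equal to $\{n:n\not\equiv-k\}$ or to $\N$.
Together with Lemma~\ref{lemma:B}, this places $H$ in the third or the second case of Theorem~\ref{thm:depths}, once $k$ is reduced modulo $p$.

\subsection{Excluding gaps when $r>1$}\label{subsec:spurious}

Assume $r>1$.
By the previous subsection we can choose $m\in S$, prime to $p$ and larger than $\kappa$, and $g\in H$ with $\delta(g)=m$ and $D(g)=p^rm$.
Set $\gamma=\alpha_gg$ and $\phi=\alpha_g'/\alpha_g$, so that $v(\phi)=m-k$.

Let $j\equiv-k$, and let $X=b\partial+\mu$ be as in Equation~\eqref{eq:full}, with $v(b\partial)=j$.
The element $b_1=g(b)a_g^{-1}-b$ of $K^p$ satisfies $v(b_1\partial)\ge j+p^rm$.
Let $X_1=b_1\partial+\mu_1$ also be as in Equation~\eqref{eq:full}.
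According to Equation~\eqref{eq:gauge}, the group $U$ contains
\[
\psi=\gamma X\gamma^{-1}-X-X_1=-b\phi+\varepsilon,
\qquad\text{where }\varepsilon=-b_1\phi+\bigl(g(\mu)-\mu\bigr)-\mu_1.
\]
Each of the three summands of $\varepsilon$ has valuation at least $j+p^rm-\kappa$, and this exceeds $j+pm$ because $r>1$ and $m>\kappa$.
By Equation~\eqref{eq:Jacobson}, the term of degree $p-1$ of $b\phi$ is $b\phi^pu^{p-1}$, whose valuation is
\[
(j+k)+p(m-k)+(p-1)k=j+pm.
\]
Hence $\psi$ has degree $p-1$, and its term of that degree has valuation $j+pm$.
That term belongs to $U$ by Lemma~\ref{lemma:leading}.

As $j$ varies, we see that $v(U)$ contains every integer congruent to $-k$.
Most $n$ are multiples of $p^r$.
Hence, by Equation~\eqref{eq:U_to_S}, $S$ has infinitely many elements in each residue class modulo $p^r$ which reduces to $-k$ modulo $p$.
Lemma~\ref{lemma:S} now shows that $S$ is almost equal to $\N$.
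Thus $H$ falls in the second case of Theorem~\ref{thm:depths}, whose proof is complete.

\section{Construction of the subgroups}\label{sec:construction}

Theorem~\ref{thm:depths} shows that the Hausdorff spectrum is contained in the set displayed in Theorem~\ref{thm:spectrum}.
To prove Theorem~\ref{thm:spectrum} it remains to realize every element of that set.

\subsection{The exceptional subgroup}\label{subsec:exceptional}

We prove Theorem~\ref{thm:exceptional}.
Consider the closed subgroup $P$ of $J$ formed by all $f$ with
\[
f(t)=\alpha_f^p\,t+\beta_f^p,\qquad\text{where }\alpha_f\in1+t\F_p[[t]]\text{ and }\beta_f\in t\F_p[[t]].
\]
Here $D(f)=\min\{p\,v(\alpha_f-1),\ p\,v(\beta_f)-1\}$.
To each $f\in P$ we associate the differential form
\[
c(f)=c_1(f)+c_2(f),\qquad\text{where }\
c_1(f)=\cC\Bigl(t\,\frac{d\alpha_f}{\alpha_f}\Bigr),\quad
c_2(f)=\frac{d\beta_f}{\alpha_f}.
\]
Let $f,g\in P$, and set $\theta=f(d\alpha_g/\alpha_g)$, a form fixed by $\cC$.
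We have $\alpha_{fg}=\alpha_ff(\alpha_g)$ and $\beta_{fg}=\beta_ff(\alpha_g)+f(\beta_g)$.
Also,
\[
f(c_1(g))=\cC\bigl((\alpha_f^pt+\beta_f^p)\theta\bigr)=\alpha_f\,\cC(t\theta)+\beta_f\theta.
\]
Consequently,
\begin{align*}
c_1(fg)&=c_1(f)+\alpha_f^{-1}\bigl(f(c_1(g))-\beta_f\theta\bigr),\\
c_2(fg)&=c_2(f)+\alpha_f^{-1}\bigl(f(c_2(g))+\beta_f\theta\bigr).
\end{align*}
The terms involving $\theta$ cancel in the sum, and so $c(fg)=c(f)+\alpha_f^{-1}f(c(g))$.
Therefore
\[
H=\{f\in P:c(f)=0\}
\]
is a closed subgroup of $J$.

To find its depths, recall that $\cC$ takes $t^{pj-1}dt$ to $t^{j-1}dt$ and annihilates all other monomials.
Suppose $f\in P$ has depth $pn$, where $n=pj-1$.
Then $v(\alpha_f-1)=n$ and $v(\beta_f)>n$.
Hence $c_1(f)$ begins with a nonzero multiple of $t^{j-1}dt$, while $c_2(f)\in t^n\F_p[[t]]\,dt$.
As $j-1<n$ we have $c(f)\ne0$, and so $pn\notin I(H)$.

All other depths which occur in $P$ are attained in $H$, by successive approximation.
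Suppose that $c(f)$ begins with $\lambda t^{j-1}dt$, where $0\ne\lambda\in\F_p$ and $j\ge1$.
Multiply $\alpha_f$ by $1+\lambda t^{pj-1}$, and keep $\beta_f$.
This adds to $c_1(f)$ a form which begins with $-\lambda t^{j-1}dt$, and it changes $c_2(f)$ by an element of $t^{pj-1}\F_p[[t]]\,dt$.
Hence it removes the first term of $c(f)$, and iterating we converge to an element of $H$.

If we start from $(\alpha_f,\beta_f)=(1,t^m)$, then only values $j\ge m$ intervene, and the limit has depth $pm-1$.
If we start from $(\alpha_f,\beta_f)=(1+t^n,0)$ with $p\nmid n+1$, then only values with $pj-1>n$ intervene, and the limit has depth $pn$.
Thus $I(H)$ is as stated in Theorem~\ref{thm:exceptional}, and its density is $1/p+(p-1)/p^2$.

\subsection{The remaining values}\label{subsec:remaining}

The following subgroups are known, from~\cite{BS,BK,Ers}, and we include them to make the proof complete.

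The automorphisms $f\in J$ with $f(t)\in t\F_p[[t^s]]$ form a closed subgroup with set of depths $s\N$, of dimension $1/s$.
The elements $f$ of $P$ with $\alpha_f^p\in K^{p^r}$ form a closed subgroup with set of depths $(p\N-1)\cup p^r\N$, of dimension $1/p+1/p^r$.

Next, consider the subgroup of those $f\in J$ with $f(t)=(at+b)/(ct+e)$ for some $a,b,c,e\in K^p$.
The numerator of $f(t)-t$ is $(a-e)t+b-ct^2$, whose three terms have incongruent valuations.
It follows that $v(e)\le v(c)$, so we may take $e=1$, and then
\[
D(f)=\min\{v(a-1),\ v(b)-1,\ v(c)+1\}.
\]
Hence this subgroup is closed, its depths are the positive integers congruent to $0$ or $\pm1$, and its dimension is $3/p$.
Those of its elements with $f(t)\in t\F_p[[t^2]]$ have precisely the even ones among these depths, as we see by taking $a$, $bt$ and $ct$ in $\F_p[[t^2]]$.
They form a closed subgroup of dimension $3/(2p)$.

Finally, for a positive integer $m=\sum_im_ip^i$, written in base $p$, set $w(m)=\sum_im_ip^{-i-1}$.
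Given $0\le\tau\le1$, let $H_\tau$ consist of those $f\in J$ for which $f(t)-t$ involves only powers $t^{pm}$ with $w(m)<\tau$.
For such $f$ we have $f(t)^p=t^p+y$ with $y\in t^{p^2}\F_p[[t^{p^2}]]$, and
\[
f(t^{pm})=\sum_{n=0}^m\binom mn t^{p(m-n)}y^n.
\]
Consider a nonzero summand with $n>0$, and let $p^i$ be the highest power of $p$ dividing $n$.
Each power $t^{pm'}$ occurring in it has $m'\equiv m-n\pmod{p^{i+1}}$, and $n_i\le m_i$ by Lucas' theorem.
Hence $m'$ has the same digits as $m$ below position $i$, and a smaller digit in position $i$, so that $w(m')<w(m)$.
Thus $H_\tau$ is a closed submonoid of the compact group $J$, and hence a subgroup.
The sequence $w(m)$ is uniformly distributed in $[0,1]$, and so $\hdim H_\tau=\tau/p$.
This realizes the interval $[0,1/p]$, and completes the proof of Theorem~\ref{thm:spectrum}.

\begin{rem}\label{rem:two}
When $p=2$ the range in Equation~\eqref{eq:range} includes all coefficients.
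The argument of Subsection~\ref{subsec:main} then yields only $U\ne0$, which is not enough to apply Lemma~\ref{lemma:S}.
We leave the Hausdorff spectrum in that case open.
\end{rem}

\end{document}
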